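\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbf A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
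\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\newcommand{\LL}{\mathbb L}
\newcommand{\wh}{\widehat}
\newcommand{\lsup}[1]{{}^L\!#1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\coh}{\mathrm{coh}}
\newcommand{\cl}{\mathrm{cl}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\spf}{Spf}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Semiorthogonal decompositions of Emerton-Gee stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a quasi-split reductive group over a $p$-adic field.
The expected $p$-adic analogue of the Fargues-Scholze conjecture predicts
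that sheaves on the Emerton-Gee stack $\cX_G$ break into pieces indexed
by the Harder-Narasimhan strata of $\Bun_G$.
We construct such a decomposition for every $G$, every $p$-adic field and every $p$.

It is a semiorthogonal decomposition of a category that contains all
bounded coherent complexes on $\cX_G$. Its pieces are categories of sheaves on
the stacks of Levi subgroups, cut out by explicit weight inequalities and
embedded fully faithfully by spectral Eisenstein series.
The index set is a translate of the Kottwitz set $B(G)$, and is $B(G)$ itself
when $G$ has connected center. The order is the Newton order.
The basic pieces are purely Galois-theoretic candidates for the target of
the $p$-adic local Langlands correspondence.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$, an extension $F/\Q_p$ of finite degree $d$, and a quasi-split
reductive group $G$ over $F$, split by a finite Galois extension $L$.
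Nothing is assumed about $p$ or about the ramification of $F$ and $L$.
Put $\Delta=\Gal(L/F)$ and $\lsup G=\wh G\rtimes\Delta$, and let $\cX_G$ be the
Emerton-Gee stack of $\lsup G$ (\cite{EG23}, \cite{Lin}, \cite{Min}).

Emerton, Gee and Hellmann expect the $p$-adic local Langlands correspondence
to be part of an equivalence between sheaves on $\Bun_G$ and coherent sheaves on
the Emerton-Gee stack, in the style of \cite{FS}; see \cite[Remark 1.4.6]{EGH}.
The stack $\Bun_G$ is stratified by the Kottwitz set $B(G)$, so there should be
a matching decomposition on the Galois side. We construct one.

For a standard Levi subgroup $M$, let $\wh P=\wh M\wh N$ be the parabolic
containing the \emph{negative} Borel. There are morphisms of derived stacks and a
spectral Eisenstein functor (cf. \cite{Zhu})
\[
\cX_M\xleftarrow{\ \qq\ }\cX_P\xrightarrow{\ \pp\ }\cX_G,
\qquad \Eis_P:=\pp_*\qq^*.
\]
To a bounded above quasi-coherent complex $\cA$ on $\cX_M$ and a
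$\Delta$-invariant $M$-dominant cocharacter $\mu$ we attach a number $\wt_\mu(\cA)$
(Definition \ref{def:probe}). It measures the highest weight of $\cA$ at the
$L$-parameters centralized by $\mu$. Set
\[
\cD(\cX_G):=\{\cF\in D^-(\cX_G)\mid
\text{for some $C$, }\wt_\lambda(\cF)\le C|\lambda|\text{ for all }\lambda\}.
\]
Let $Z_M=Z(\wh M)^\Delta$. A character $\chi$ of $Z_M$ determines a rational
weight $\chi^\natural$ fixed by $\Delta$ and by the Weyl group of $\wh M$.
Let $\rho$ and $\rho_M$ be the half sums of the positive roots of $\wh G$ and $\wh M$.
The \emph{window} attached to $(M,\chi)$ is
\[
\cW_M(\chi):=\{\cA\in D^-(\cX_M)\mid Z_M\text{ acts by }\chi,\
\wt_\mu(\cA)\le\la\chi^\natural+d\rho_M,\mu\ra\text{ for all }\mu\}.
\]
Finally, let $\fB$ be the set of pairs $b=(M,\chi)$ such that
\[
\nu_b:=\chi^\natural-d(\rho-\rho_M)
\]
is strictly positive on the positive coroots of $\wh G$ outside $\wh M$.
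Write $b\le b'$ if $\chi$ and $\chi'$ agree on $Z_G$ and $\nu_{b'}-\nu_b$ is a
nonnegative combination of positive roots of $\wh G$.

\begin{thm}[Proposition \ref{prop:coh}, Theorems \ref{thm:ff} and \ref{thm:sod},
Proposition \ref{prop:BG}]\label{thm:main}
(1) $\cD(\cX_G)$ contains $D^b_\coh(\cX_G)$.

(2) For $b=(M,\chi)\in\fB$, the functor $\Eis_P:\cW_M(\chi)\to\cD(\cX_G)$ is
fully faithful. Call its image $\cD_b$.

(3) All morphisms, of any degree, from $\cD_{b'}$ to $\cD_b$ vanish unless $b\le b'$.

(4) Every object of $\cD(\cX_G)$ is a finite successive extension of objects of
the $\cD_b$. Thus there is a semiorthogonal decomposition
\[
\cD(\cX_G)=\la\,\cD_b\mid b\in\fB\,\ra .
\]

(5) If $G$ has connected center, or if $d$ is even, then $\fB\cong B(G)$ as
ordered sets, and the basic elements are the pairs with $M=G$.
\end{thm}

\begin{remark}
(1) The closest earlier work concerns $\GL_2(\Q_p)$. For $p\ge5$,
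Dotto, Emerton and Gee construct the Langlands functor in \cite{DEG}.
A semiorthogonal decomposition motivated by $\Bun_G$, and a computation of the
image of that functor, are sketched in \cite[Section 7.5]{EGH}.
We do not know of a previous result for any other nonabelian group.

(2) Windows, and decompositions into their parabolic inductions, come from
geometric invariant theory (\cite{SVdB}, \cite{HLS}, \cite{HL}).
Bu, P\u adurariu and Toda treat quasi-smooth stacks with a good moduli space in \cite{BPT}.
P\u adurariu and Toda propose in \cite{PT}, for Higgs bundles, that such
decompositions are Langlands dual to Harder-Narasimhan stratifications.
We take from \cite{PT} the idea of reading weights on a quasi-smooth thickening
of a point. The induction in Section \ref{sec:sod} uses optimal cocharacters as in \cite{Kem}.

(3) For $G=\GL_n$ every $\cD_b$ is nonzero, and the basic windows contain the
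half-canonical bundles of smooth potentially crystalline stacks of regular weight.
For $G$ split and $\nu_b$ regular, $\cD_b$ is the bounded above derived category of
smooth representations of the maximal torus, as $\Bun_G$ predicts.
See Section \ref{sec:examples}.

(4) We do not identify the other windows with categories of representations.
For the basic windows, that would be the $p$-adic local Langlands correspondence itself.
We also do not claim that the graded pieces of a coherent complex are coherent.
This is why the theorem is stated for $\cD(\cX_G)$.
\end{remark}

The methods of invariant theory do not apply to $\cX_G$, for three reasons.
\begin{center}
\begin{tabular}{lcc}
\toprule
 & \textbf{With a good moduli space} & \textbf{Emerton-Gee}\\
\midrule
\textbf{The stack} & algebraic & formal\\
\textbf{Closed stabilizers} & linearly reductive & e.g. $\wh G$ mod $p$\\
\textbf{The morphism $\pp$} & proper & not proper\\
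\bottomrule
\end{tabular}
\end{center}
The last is the most serious. It occurs already for $\GL_2(\Q_p)$, where
a family of reducible representations can specialize to an irreducible one.
Our substitute for properness is that only a character can escape to infinity.
Let $\cC$ be the affine formal scheme of continuous characters of $F^\times$.

\begin{thm}[Lemma \ref{lem:tower}, Theorem \ref{thm:proj}]
The morphism $\qq$ is representable by quasi-smooth algebraic stacks of finite
presentation, and $\pp$ is representable by derived schemes.
A suitable character of $\lsup P$ makes $\cX_P\to\cX_G\times\cC$ projective on
classical truncations.
\end{thm}

The assertion about $\qq$ excludes the pathology discussed at the end of
\cite[Section 5]{Lin}. The assertion about $\pp$ follows from the main theorem of
\cite{Lin}, applied to $M$, by degenerating a filtration to its associated graded.
Projectivity gives a bound of Borel-Weil-Bott type, in which Tate's Euler
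characteristic formula supplies the factor $d$.

\begin{thm}[Theorem \ref{thm:bott}]
For $\cA\in D^-(\cX_M)$ and $\lambda$ dominant,
\[
\wt_\lambda(\Eis_P\cA)-d\la\rho,\lambda\ra\le
\max_\mu\bigl(\wt_\mu(\cA)-d\la\rho,\mu\ra\bigr),
\]
where $\mu$ runs over the $\Delta$-invariant $M$-dominant Weyl conjugates of $\lambda$.
\end{thm}

\section{The parabolic correspondence}

\subsection{Notation}
Let $\cO$ be the ring of integers of a finite extension of $\Q_p$.
We regard $\wh G$ as a pinned group over $\cO$, with maximal torus $\wh T$ and
Weyl group $W$. Put $\Lambda=X_*(\wh T)^\Delta$, and let $\Lambda^+$ be its
dominant part. Fix a rational inner product on $X_*(\wh T)_\Q$ invariant under
$W$ and $\Delta$, and use it to identify weights with coweights.

Standard Levi subgroups correspond to $\Delta$-stable sets of simple roots, and
we allow $M=G$. Let $A_M$ be the maximal subtorus of $Z_M$.
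Let $\Phi_N$ be the set of positive roots outside $\wh M$; these are the weights
of $\fg/\fp$, and the negatives of the weights of $\wh N$.
The centralizer of $\lambda\in\Lambda^+$ is a standard Levi $M_\lambda$.
The weight $\chi^\natural$ is characterized by its invariance and by
$\la\chi^\natural,\lambda\ra=\la\chi,\lambda\ra$ for $\lambda\in X_*(A_M)$.

\subsection{Derived Emerton-Gee stacks}
A \emph{test ring} is an animated $\cO$-algebra $R$ such that $\pi_0R$ is of
finite type over some $\cO/p^a$ and each $\pi_iR$ is a finite $\pi_0R$-module.
Its spectrum is a \emph{test scheme}. For a prestack $\cY$ on test rings, $D(\cY)$
is the limit of the categories $D(S)$ over all test schemes $S\to\cY$.
The subcategory $D^-(\cY)$ consists of the objects that are bounded above uniformly in $S$.
All functors, including $\Hom$, $\Gamma$ and $\Sym$, and all fiber products are derived.
Degrees are cohomological, and absolute cotangent complexes are taken over $\cO$.

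The cyclotomic period ring of \cite{EG23} makes sense for test rings:
$\A_{F,R}=\A_F\otimes_{\A_{\Q_p}}R(\!(u)\!)$.
It carries $\varphi$ and a topological generator $\gamma$ of the cyclotomic
$\Z_p$-extension's Galois group.
Let $\wh H$ be $\wh G$, $\wh M$, or a quotient of $\wh P$ by a term of the
filtration of $\wh N$ used below, and put $\lsup H=\wh H\rtimes\Delta$.
A point of $\cX_H(R)$ is an $\lsup H$-torsor $\cT$ over $\A_{F,R}$ with commuting
isomorphisms $\varphi^*\cT\cong\cT$ and $\gamma^*\cT\cong\cT$.
It comes with an identification of $\cT/\wh H$ with the $\Delta$-torsor
$\cT_{\mathrm{std}}$ attached to $L/F$, and $\gamma$ must act continuously over $\pi_0R$.
Continuity amounts to the topological nilpotence of $\gamma-1$
(\cite[Appendix D]{EG23}). It therefore passes to subquotients and extensions,
and for parabolics it can be tested on the Levi quotient.

We use the following facts.

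\begin{itemize}
\item[(X1)] For a representation $V$ of $\lsup H$, the Herr complexes of the
associated $(\varphi,\Gamma)$-modules form a perfect complex $C(V)$ on $\cX_H$,
of amplitude $[0,2]$ and rank $-d\rk V$.
For discrete rings this is \cite[Theorem 5.1.22]{EG23} with Tate's Euler
characteristic formula. The general case follows, since
$\A_{F,R}\otimes_R\pi_0R=\A_{F,\pi_0R}$.

\item[(X2)] $\cX_H$ is nilcomplete and infinitesimally cohesive, with tangent
complex $C(\mathfrak h)[1]$. This is inherited from $B\lsup H$, because
$R\mapsto\A_{F,R}$ preserves Postnikov towers and square-zero extensions.
In particular $\cX_H$ is quasi-smooth. A fiber product of test schemes and
stacks $\cX_H$ is a derived scheme, almost of finite presentation, as soon as its
classical truncation is a scheme of finite type (\cite[Theorem C.0.9]{TV}).

\item[(X3)] For an embedding $\lsup M\to\GL_n$, the morphism
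$\cX_M^\cl\to\cX_{\GL_n}^\cl$ is representable by algebraic stacks of finite
presentation (\cite[Theorem 1.1(1)]{Lin}). The target is a Noetherian formal
algebraic stack, and is an increasing union of closed algebraic substacks of
finite type (\cite{EG23}).

\item[(X4)] The stack of rank one $(\varphi,\Gamma)$-modules is $\cC\times B\Gm$
(\cite[Chapter 7]{EG23}).

\item[(X5)] The framed deformation rings of $\lsup G$-valued parameters over
finite fields are local complete intersections, flat over $\cO$ of relative
dimension $(d+1)\dim\wh G$ (\cite[Theorem 1.1]{PQ}).
Consequently $\cX_G$ has no derived structure: it is the formal algebraic stack
$\cX_G^\cl$. This deduction is the main theorem of \cite{Min}. Min works with a
prismatic model, but the deduction only uses the truncation and (X2).
In particular $D^b_\coh(\cX_G)$ is a full subcategory of $D^-(\cX_G)$.
\end{itemize}

Fact (X5) is needed only for Proposition \ref{prop:coh} and Section \ref{sec:examples}.

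Over a test scheme, a Herr complex can be written $E^0\to E^1\to E^2$ with the
$E^i$ finite projective. If a split torus acts, this can be done equivariantly.
Over a discrete ring, the $(\varphi,\gamma)$-invariants are then represented by
the affine scheme $\ker(E^0\to E^1)$. Moreover, the vanishing of an element of
$\A_{F,R}$ is a closed condition on $\spec R$.
It follows that $\cX_G$ has affine diagonal of finite type.

The group $BZ_M$ acts on $\cX_M$. So $D(\cX_M)$ is the product of its
$\chi$-isotypic parts, and every $S\to\cX_M$ extends canonically to
$S\times BA_M\to\cX_M$.

\subsection{Graded points}

\begin{lem}\label{lem:graded}
Let $S$ be a connected classical test scheme. A morphism $S\times B\Gm\to\cX_G$
comes from a unique $\lambda\in\Lambda^+$ and a morphism $S\to\cX_{M_\lambda}$,
with $\Gm$ acting through $\lambda$.
\end{lem}

\begin{proof}
Write $S=\spec R$ and let $\cT$ be the torsor. By (X1), endomorphisms of
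$(\varphi,\Gamma)$-modules commute with the base change $R\to R[t^{\pm1}]$.
So the $\Gm$-action grades each module associated to $\cT$, compatibly with tensor
products. It is thus given by a cocharacter $\vartheta$ of $\operatorname{Aut}(\cT)$
over $\A_{F,R}$ that commutes with $\varphi$ and $\gamma$.

A local section $t$ of $\cT$ turns $\vartheta$ into a cocharacter $\vartheta_t$ of
$\wh G$. Its conjugacy class is a locally constant $\Delta$-equivariant function
on $\cT_{\mathrm{std}}$, invariant under $\varphi$ and $\gamma$.
The invariant functions on $\cT_{\mathrm{std}}$ are just $R$, so this class is
constant and contains a unique $\lambda\in\Lambda^+$.
The sections $t$ with $\vartheta_t=\lambda$ form the required $\lsup{M_\lambda}$-torsor.
\end{proof}

We call $\lambda$ the \emph{type} of the graded point. Likewise, a graded point of
$\cX_M$ has an $M$-dominant type $\mu\in\Lambda$. The type of a graded point of
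$\cX_P$ is that of its image in $\cX_M$. Its image in $\cX_G$ then has as its type
the dominant conjugate of $\mu$, since cocharacters of $\wh P$ are conjugate into $\wh T$.

Let $V$ be a complex of graded vector spaces whose part of positive weight has
finite-dimensional cohomology. Put
\[
e(V):=-\sum_{n>0}\ \sum_i(-1)^i\,n\dim H^i(V_n).
\]
This is additive in exact triangles. By (X2), $\LL_\pp=C(\fg/\fp)^\vee$.
Take a graded point of $\cX_P$ over a finite field, of type $\mu$, and let
$\lambda$ be the dominant conjugate of $\mu$. Applying (X1) to each graded piece
of $\fg/\fp$ gives
\begin{equation}\label{eq:euler}
e(\LL_\pp)=d\sum_{\alpha\in\Phi_N}\max(0,-\la\alpha,\mu\ra)=d\la\rho,\lambda-\mu\ra .
\end{equation}

\subsection{The morphism $\qq$}
The next lemma is a derived form of the d\'evissage in \cite[Section 5]{Lin}.

\begin{lem}\label{lem:tower}
Let $S\to\cX_M$ be a test scheme and put $\cX_{P,S}=S\times_{\cX_M}\cX_P$.
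There are $A_M$-graded vector bundles $\cE^0,\cE^1,\cE^2$ on $S$, whose weights are
restrictions of roots in $\Phi_N$, and $A_M$-equivariant morphisms
$S^\flat\to U\to\cX_{P,S}$ over $S$, with the following properties.

(1) $U$ is an iterated derived zero locus in $\spec\Sym\cE^1$.

(2) $U\to\cX_{P,S}$ is a smooth cover. Through any of its projections, the $n$-th
term of the \v Cech nerve is $U\times_S\spec\Sym((\cE^0)^{\oplus n})$.

(3) $S^\flat$ is the fiber of $U$ over the zero section of $\spec\Sym\cE^1$, and
$S^\flat\cong\spec\Sym(\cE^2[1])$. The composite $S\to S^\flat\to\cX_P$ is induced by
$\lsup M\subset\lsup P$.

If $\Gm$ acts on $S$ and the morphism to $\cX_M$ descends to $[S/\Gm]$, then
everything can be made $\Gm\times A_M$-equivariant.
\end{lem}

In particular $\qq$ is representable by quasi-smooth algebraic stacks of finite
presentation, and $S^\flat\to\cX_{P,S}$ is quasi-smooth.

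\begin{proof}
Choose $\lambda$ with $M_\lambda=M$. Let $\wh N_i\subset\wh N$ be generated by the
root groups of the $-\alpha$ with $\la\alpha,\lambda\ra>i$.
Then $V_i=\wh N_i/\wh N_{i+1}$ is a vector group on which $\lsup P$ acts linearly
through $\lsup M$. So $B(\lsup P/\wh N_{i+1})\to B(\lsup P/\wh N_i)$ is a pullback of
the zero section of $B^2V_i$ over $B\lsup M$.

Put $Y_i=S\times_{\cX_M}\cX_{P/N_i}$ and $E_i=C(V_i)|_S$.
Taking points over $\A_{F,R}$ and then $(\varphi,\gamma)$-fixed points, we see that
$Y_{i+1}$ is the zero locus of an equivariant morphism from $Y_i$ to the total
space of $E_i[2]$.

Start with $U_0=Y_0=S$, and suppose that an affine $U_i\to Y_i$ has been
constructed. Since $U_i$ is affine, $U_i\to E_i[2]$ lifts equivariantly to
$U_i\to E_i^2$. Then
\[
U_i\times_{Y_i}Y_{i+1}=[U_{i+1}/E_i^0],\qquad U_{i+1}:=U_i\times_{E_i^2}E_i^1 .
\]
Let $U$ be the last $U_i$ and put $\cE^j=\bigoplus_i(E_i^j)^\vee$. This gives (1).
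The morphism $U\to\cX_{P,S}$ is an iterated torsor under the $E_i^0$.
Such torsors are equivariantly trivial over affine schemes, which gives (2).

The scheme $S^\flat$ is obtained from $S$ by taking successive zero loci of
equivariant sections of the $E_i^2$. These sections vanish in $\pi_0$, because
$A_M$ acts trivially on $\pi_0\cO_S$ and has no zero weight on $E_i^2$.
So $S^\flat\cong\spec\Sym(\cE^2[1])$. For the same reason of weights, $\cX_{P,S}\to S$
has a unique equivariant section. This gives (3).
\end{proof}

\subsection{The morphism $\pp$}

\begin{lem}\label{lem:sub}
Let $R$ be a discrete test ring, and let $\cL\to D$ be a morphism of \'etale
$(\varphi,\Gamma)$-modules over $R$ with $\cL$ of rank one. If it is nonzero at
every closed point of $\spec R$, then it is the inclusion of a subbundle.
\end{lem}

\begin{proof}
We may assume $pR=0$, so that $\varphi(u)=u^p$. Let $Q$ be the cokernel of the dual
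map. By Fontaine's equivalence, $Q/\mathfrak mQ=0$ for each maximal ideal
$\mathfrak m$ of $R$.

The annihilator $I\subset R(\!(u)\!)$ of $Q$ is $\varphi$-stable. If
$g\in I\cap R[\![u]\!]$, then $\varphi^n(g)$ converges to the constant term of $g$.
This constant lies in $I$, since ideals of $R[\![u]\!]$ are closed.
Hence all coefficients of elements of $I$ lie in $I$, and $I$ is generated by
$I\cap R$. If $I\cap R\subset\mathfrak m$, then the maximal ideal
$\mathfrak mR(\!(u)\!)$ is in the support of $Q$, a contradiction. So $Q=0$.
\end{proof}

Choose a representation $V$ of $\lsup G$ and an $\lsup P$-stable line $\ell\subset V$
giving a closed immersion $\lsup G/\lsup P\to\mathbf P(V)$.
By (X4), the character $\ell$ defines morphisms $\cX_P^\cl\to\cX_M^\cl\to\cC$.

\begin{thm}\label{thm:proj}
Let $Z\to\cX_G$ be a test scheme and put $Y=Z\times_{\cX_G}\cX_P$.
Then $Y$ is a derived scheme. There are a closed subscheme $\cC_0\subset\cC$ of
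finite type and a closed immersion
\[
Y^\cl\hookrightarrow Z^\cl\times\cC_0\times\mathbf P^n .
\]
If $\Gm$ acts on $Z$ and the morphism to $\cX_G$ descends to $[Z/\Gm]$, then the
immersion can be made equivariant, with $\Gm$ acting trivially on $\cC_0$ and
linearly on $\mathbf P^n$.
\end{thm}

\begin{proof}
By (X2) we may work with classical truncations throughout.
Embed $\lsup G$ in some $\GL_m$, and choose a closed algebraic substack
$\cX^0\subset\cX_{\GL_m}$ of finite type through which $Z$ factors.
By (X3), its preimage $\cX_M^0$ in $\cX_M$ is algebraic of finite type.
So $\cX_M^0\to\cC$ factors through a closed subscheme $\cC_0$ of finite type.

We claim that $Y\to\cX_M$ factors through $\cX_M^0$. Choose $\lambda$ with
$M_\lambda=M$. Conjugation by $\lambda(t)^{-1}$ extends to a family of
endomorphisms of $\lsup P$ over $\A^1$, whose value at $t=0$ is the projection to
$\lsup M$. Pushing out $y\in Y(R)$ along this family gives a point of $\cX_P(R[t])$.
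Over $R[t^{\pm1}]$ it is isomorphic to the constant family $y$.
Thus the preimage of $\cX^0$ is a closed subscheme of $\spec R[t]$ that contains
$\spec R[t^{\pm1}]$, and so it is all of $\spec R[t]$.
Setting $t=0$ proves the claim.

Let $D$ be the $(\varphi,\Gamma)$-module over $Z$ attached to $V$, and let $\cL$ be the
universal rank one module over $\cC_0$. Write the Herr complex of
$\cL^\vee\otimes D$ over $Z\times\cC_0$ as $E^0\to E^1\to E^2$.
A point of $Y(R)$ is a $(\varphi,\gamma)$-stable line subbundle of $D_R$ that lies in
$\cT/\lsup P\subset\mathbf P(D_R)$. By (X4) and the claim, this line is
$\cL_c\otimes_RJ$ for a unique $c\in\cC_0(R)$ and an invertible $R$-module $J$.

By Lemma \ref{lem:sub}, subbundles of this form correspond to pairs consisting of
$c$ and a line subbundle $J\subset E^0_R$ killed by $E^0\to E^1$.
These form a closed subscheme of $\mathbf P(E^0)$, and lying in $\cT/\lsup P$ is a
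further closed condition. Finally, write $E^0$ as a summand of a free module.
In the equivariant case, take all these modules to be graded.
\end{proof}

So $\pp_*$ commutes with base change. The fibers of $Y^\cl\to Z^\cl\times\cC_0$ have
dimension less than $\rk V$, so $\pp_*$ preserves $D^-$.

\section{Probes and weights}

\subsection{Definitions}
For a graded complex $K$, let $\tp K\in\Z\cup\{\pm\infty\}$ be the supremum of the
$n$ with $K_n\ne0$.

\begin{dfn}
Let $B$ be a $\Z$-graded animated $\cO$-algebra, almost of finite presentation.
We call $Z=\spec B$ \textbf{negative} if $\pi_0B$ has weights $\le0$.
Its fixed locus is then $Z^0=\spec(\pi_0B)_0$.

An equivariant morphism $g$ from a derived scheme with $\Gm$-action is
\textbf{good} if, at every closed fixed point, the part of $\LL_g$ of positive
weight lies in degrees $\ge-1$.
\end{dfn}

Quasi-smooth morphisms are good, and good morphisms are stable under composition
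and base change. Every nonempty closed invariant subset of a negative $Z$ meets $Z^0$.

Let $g:Z'\to Z$ be a good morphism of negative schemes. Then $H^0(\LL_g)$ has no
positive weights, so the positive part of $\LL_g|_{Z'^0}$ is a vector bundle in
degree $-1$. If $Z'$ is connected, $e(\LL_g)$ is the sum of the weights of this
bundle, at any fixed point.

\begin{dfn}\label{def:probe}
A \textbf{probe} of $\cX_H$ is a connected negative test scheme $Z$ with a morphism
$[Z/\Gm]\to\cX_H$ such that $Z\to\cX_H$ is good.
Its \textbf{type} is that of $Z^0\times B\Gm\to\cX_H$.

Since $\cX_H$ is quasi-smooth, $Z\to\spec\cO$ is good. Put $c(Z)=e(\LL_Z)\ge0$.
For $\cF\in D^-(\cX_H)$, put
\[
\wt_Z(\cF)=\tp\Gamma(Z,\cF)-c(Z),\qquad
\wt_\mu(\cF)=\sup_{Z\text{ of type }\mu}\wt_Z(\cF).
\]
\end{dfn}

Here $\Gamma(Z,\cF)$ is the graded complex of all sections over $Z$.
By Lemma \ref{lem:app}(1), $\tp\Gamma(Z,\cO_Z)=c(Z)$. So for a line bundle,
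$\wt_Z$ is simply its weight at the fixed points.
A bound $\wt_\mu\le w$ is stable under shifts, cones and summands.
Statements about disconnected schemes are to be read one component at a time.

\begin{lem}\label{lem:refine}
Let $Z_1$ and $Z_2$ be probes of $\cX_G$. Let $S$ be a classical test scheme mapping
to $Z_1^0$ and $Z_2^0$, and suppose that the two morphisms $S\times B\Gm\to\cX_G$ are
isomorphic. Then there is a negative test scheme $Z_3$ with good morphisms to $Z_1$
and $Z_2$ over $\cX_G$, such that $S\to Z_1^0\times Z_2^0$ lifts to $Z_3^0$.
\end{lem}

\begin{proof}
The product $Z_1\times_{\cX_G}Z_2$ is a test scheme with $\Gm$-action, and both
projections are good. Choose homogeneous generators of its $\pi_0$, and let $Z_3$
be the derived zero locus of those of positive weight.
\end{proof}

\subsection{The weights of an Eisenstein series}

\begin{thm}\label{thm:bott}
For $\cA\in D^-(\cX_M)$ and $\lambda\in\Lambda^+$,
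\[
\wt_\lambda(\Eis_P\cA)\le\max_\mu\bigl(\wt_\mu(\cA)+d\la\rho,\lambda-\mu\ra\bigr),
\]
where $\mu$ runs over the $M$-dominant elements of $W\lambda\cap\Lambda$.
\end{thm}

\begin{proof}
Let $Z$ be a probe of type $\lambda$, and let $Y=Z\times_{\cX_G}\cX_P$. Then
$\Gamma(Z,\Eis_P\cA)=\Gamma(Y,\qq^*\cA)$. Embed $Y^\cl$ as in Theorem \ref{thm:proj},
and order the homogeneous coordinates $x_0,\dots,x_n$ so that their weights satisfy
$a_0\ge\dots\ge a_n$.

Let $Y_i\subset Y$ be the invariant affine open $x_i\neq0$. Let $Z_i\subset Y_i$ be the
derived zero locus of the functions $f_j=x_j/x_i$ for $j<i$.
The sets $|Z_i|$ stratify $Y$, so $\Gamma(Y,\qq^*\cA)$ has a finite filtration whose
graded pieces are the local cohomology complexes $\Gamma_{Z'}(Y_i,\qq^*\cA)$.
Here $Z'$ runs over the connected components of the $Z_i$, which we call \emph{cells}.

The ring $\pi_0\cO(Z_i)$ is generated over $\cO(Z^\cl\times\cC_0)$ by the $x_j/x_i$
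with $j>i$, so each cell is negative. The morphisms $Z'\to Y$ and $\qq$ are
quasi-smooth, and $Y\to\cX_P$ is a base change of $Z\to\cX_G$.
Hence $Z'$ is a probe of $\cX_M$, of some type $\mu\in W\lambda$.
By \eqref{eq:euler} and the additivity of $e$,
\[
c(Z')=c(Z)+d\la\rho,\lambda-\mu\ra+\sum_{j<i}(a_j-a_i).
\]

Compute local cohomology as the colimit of the Koszul complexes on powers of the
$f_j$. This gives an exhaustive increasing filtration whose graded pieces are shifts of
\[
\Gamma(Z',\cA)\cdot\prod_{j<i}f_j^{-k_j},\qquad k_j\ge1 .
\]
The weight of $f_j$ is $a_j-a_i\ge0$. Therefore
\begin{equation}\label{eq:cell}
\tp\Gamma_{Z'}(Y_i,\qq^*\cA)\le c(Z)+\wt_\mu(\cA)+d\la\rho,\lambda-\mu\ra ,
\end{equation}
and the theorem follows.
\end{proof}

For $b=(M,\chi)\in\fB$ we have $\chi^\natural+d\rho_M=\nu_b+d\rho$, and $\nu_b$ is
dominant. So the theorem gives
\begin{equation}\label{eq:polygon}
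\wt_\lambda(\Eis_P\cA)\le\la\nu_b+d\rho,\lambda\ra
\qquad(\cA\in\cW_M(\chi),\ \lambda\in\Lambda^+).
\end{equation}
In particular $\Eis_P\cW_M(\chi)\subset\cD(\cX_G)$.

\subsection{Coherent complexes}

\begin{prop}\label{prop:coh}
$D^b_\coh(\cX_G)\subset\cD(\cX_G)$.
\end{prop}

\begin{proof}
Let $\cF\in D^b_\coh(\cX_G)$. There are finitely many $M$, so we fix one and bound
$\wt_\lambda(\cF)$ for $M_\lambda=M$. By (X3) there is a smooth affine cover
$S\to\cX_{M,\mathrm{red}}$ of finite type. Write the $A_M$-graded complex
$E=C(\fg)|_S$ as $E^0\to E^1\to E^2$, and put $Z_S=\spec\Sym((E^2)^\vee[1])$.

We extend $S\times BA_M\to\cX_G$ to $[Z_S/A_M]$ along the Postnikov tower, using (X2).
At the first stage we use the canonical class in $H^2(E\otimes(E^2)^\vee)$.
The later obstructions lie in $H^{i+2}(E\otimes\bigwedge^i(E^2)^\vee)=0$.

Let $Z_s$ be the fiber of $Z_S$ at a closed point $s$. The morphism $Z_s\to\cX_G$ is
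surjective on $H^1$ of tangent complexes, so it is quasi-smooth.
By (X5) it lifts to the framed deformation ring $R_s$.
Then $\cO(Z_s)$ is a Koszul complex over $R_s$, and comparing ranks of cotangent
complexes shows that its length is $(d+1)\dim\wh G+1+\rk E^2$.
So the complexes $\Gamma(Z_s,\cF)$ are bounded uniformly in $s$.
They are the fibers of the pseudo-coherent $\cO_S$-module $\Gamma(Z_S,\cF)$.
This module is therefore perfect, and has finitely many $A_M$-weights.

For each $\lambda$ with $M_\lambda=M$, the components of $Z_S$ are probes of type
$\lambda$. We have just shown that $\wt_{Z_S}(\cF)\le C|\lambda|$, with $C$
independent of $\lambda$.

Now let $Z$ be any probe of type $\lambda$, and let $z\in Z^0$ be a closed point.
By Lemma \ref{lem:graded}, after a finite extension of its residue field, the graded
point at $z$ is isomorphic to one coming from $S$.
Choose a common refinement $Z_3$ by Lemma \ref{lem:refine}.
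Apply Lemma \ref{lem:app}(1) to $Z_3\to Z_S$, and then Lemma \ref{lem:app}(3) to
$Z_3\to Z$. We find that $\Gamma(Z,\cF)$, localized at $z$, has weights at most
$C|\lambda|+c(Z)$. Since $z$ is arbitrary, $\wt_Z(\cF)\le C|\lambda|$.
\end{proof}

\section{Constant terms}

\subsection{The standard probes}
Let $S\to\cX_M$ be a test scheme, and choose $S^\flat$ as in Lemma \ref{lem:tower}.
Let $\delta=(\det\cE^2)[\rk\cE^2]$ be the top piece of the exterior algebra
$\cO(S^\flat)$. For $\cF\in D^-(\cX_G)$, define the $A_M$-graded $\cO_S$-module
\[
N(\cF,S):=\Gamma(S^\flat,\cF)\otimes_{\cO_S}\delta^{-1}.
\]

\begin{lem}\label{lem:standard}
(1) If $\lambda\in\Lambda^+\cap X_*(A_M)$, then the $\lambda$-weights of $N(\cF,S)$ are at
most $\wt_\lambda(\cF)$.

(2) If $M_\lambda=M$ and $w=\wt_\lambda(\cF)$ is finite, then $w$ is a
$\lambda$-weight of $N(\cF,S)$ for some $S$.
\end{lem}

\begin{proof}
(1) Let $\Gm$ act through $\lambda$, and consider
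$S^\flat\to\cX_{P,S}\to\cX_P\to\cX_G$. The first morphism is quasi-smooth.
The second has cotangent complex $\LL_{S/\cX_M}$, of weight zero.
The third has cotangent complex $C(\fg/\fp)^\vee$, of weights $\le0$.
So $S^\flat$ is a probe of type $\lambda$, and $c(S^\flat)$ is the weight of $\delta$.

(2) Choose a probe $Z$ of type $\lambda$ with $\wt_Z(\cF)=w$, and put $S=Z^0$.
Lemma \ref{lem:graded} gives $S\to\cX_M$. By Lemma \ref{lem:tower}(3), the probes $Z$
and $S^\flat$ induce the same graded point on $S$.
Let $Z_3$ be a common refinement; then $Z_3^0\to Z^0$ is surjective.
By Lemma \ref{lem:app}(1) for $Z_3\to Z$, some component $Z'$ of $Z_3$ has
$\wt_{Z'}(\cF)=w$. By the same lemma for $Z'\to S^\flat$, we cannot have
$\wt_{S^\flat}(\cF)<w$.
\end{proof}

\subsection{The leading constant term}

\begin{prop}\label{prop:CT}
Let $\lambda\in\Lambda^+$, $M=M_\lambda$ and $w\in\Z$. Let $\cF\in D^-(\cX_G)$ satisfy
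$\wt_\lambda(\cF)\le w$. There are an object $\CT^w_\lambda(\cF)\in D^-(\cX_M)$ of
$\lambda$-weight $w$ and a morphism $\cF\to\Eis_P\CT_\lambda^w(\cF)$ that induces
\[
\Hom(\CT^w_\lambda(\cF),\cA)\xrightarrow{\ \cong\ }\Hom(\cF,\Eis_P\cA)
\]
for all $\cA\in D^-(\cX_M)$ of $\lambda$-weight $w$.
For every $S\to\cX_M$, the restriction $\CT^w_\lambda(\cF)|_S$ is the part of
$N(\cF,S)$ of $\lambda$-weight $w$.

In particular, $\CT^w_\lambda$ is exact, and $\CT^w_\lambda(\cF)=0$ if and only if
$\wt_\lambda(\cF)<w$.
\end{prop}

\begin{proof}
First fix $S$. All morphisms below are $A_M$-equivariant, and we omit pullbacks from
the notation. The pairing $\cO(S^\flat)\otimes_{\cO_S}\cO(S^\flat)\to\delta$ is perfect.
So for every graded $\cO_S$-module $K$,
\begin{equation}\label{eq:frob}
\Hom_{S^\flat}(\cF,K)=\Hom_S(N(\cF,S),K).
\end{equation}
By Lemma \ref{lem:standard}(1), this vanishes if $K$ has $\lambda$-weights $>w$.

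Suppose that $K$ has $\lambda$-weights $\ge w$. Filter $K\otimes\cO(U)$ by the powers of
the augmentation ideal of $\Sym\cE^1$. The graded pieces are
$K\otimes\Sym^j\cE^1\otimes\cO(S^\flat)$. The filtration is finite in each weight,
because $\cE^1$ has positive $\lambda$-weights, and so it is complete as a filtration
of graded modules. The pieces with $j>0$ receive no morphisms from $\cF$. Hence
\[
\Hom_U(\cF,K)=\Hom_{S^\flat}(\cF,K).
\]
Apply this to $K\otimes\Sym((\cE^0)^{\oplus n})$, which is the sum of $K$ and a module
of weights $>w$. By Lemma \ref{lem:tower}(2), the cosimplicial object
$\Hom(\cF,K)$ on the \v Cech nerve of $U$ is constant. By descent and \eqref{eq:frob},
\[
\Hom_{\cX_{P,S}}(\cF,K)=\Hom_S(N(\cF,S)_w,K),
\]
where $N(\cF,S)_w$ is the part of $\lambda$-weight $w$.

So $N(\cF,S)_w$ corepresents a functor that involves no choices.
Its formation commutes with base change in $S$, since $U$ and $S^\flat$ can be pulled back.
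Let $\overline\cX_M$ be the quotient prestack of $\cX_M$ by $BA_M$.
Over a test scheme $S\to\overline\cX_M$, the stacks $\cX_M$ and $\cX_P$ become
$S\times BA_M$ and $[\cX_{P,S}/A_M]$. Thus the objects $N(\cF,S)_w$ glue to an object
$\CT_\lambda^w(\cF)$ of $D(\cX_M)$. Taking the limit over $S$ gives
\[
\Hom(\CT_\lambda^w(\cF),\cA)=\Hom(\pp^*\cF,\qq^*\cA)=\Hom(\cF,\Eis_P\cA).
\]

This object is bounded above on each $S$. The top degree of a bounded above complex
is unchanged by passing to the reduced scheme or to a smooth cover.
So the bound is uniform, because $\cX_{M,\mathrm{red}}$ is of finite type.
The last assertion follows from Lemma \ref{lem:standard}.
\end{proof}

\begin{lem}\label{lem:CTweights}
In the situation of Proposition \ref{prop:CT}, let $\mu\in\Lambda$ be $M$-dominant. Then
\[
\wt_\mu(\CT_\lambda^w(\cF))\le\liminf_{n\to\infty}\bigl(\wt_{\mu+n\lambda}(\cF)-nw\bigr).
\]
\end{lem}

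\begin{proof}
Let $Z$ be a probe of $\cX_M$ of type $\mu$. Construct $Z^\flat$ equivariantly for
$\Gm\times A_M$, and let $\Gm$ act on it by $t\mapsto(t,\lambda(t)^n)$.
Then $Z^\flat$ is negative, as it has the same truncation as $Z$.

For $n$ large, $\mu+n\lambda$ is dominant, and at the fixed points $\cE^2$ has positive
weights and $C(\fg/\fp)^\vee$ has negative weights.
As in Lemma \ref{lem:standard}(1), $Z^\flat$ is then a probe of $\cX_G$ of type
$\mu+n\lambda$, and $c(Z^\flat)-c(Z)$ is the weight of $\delta$.
So $N(\cF,Z)$ has weights at most $\wt_{\mu+n\lambda}(\cF)+c(Z)$.
It contains $\Gamma(Z,\CT_\lambda^w(\cF))$ as a summand, with the grading shifted by $nw$.
\end{proof}

\subsection{Full faithfulness}

\begin{thm}\label{thm:ff}
Let $b=(M,\chi)\in\fB$ and $\cA\in\cW_M(\chi)$. Choose $\lambda\in\Lambda^+$ with
$M_\lambda=M$, and put $w=\la\chi,\lambda\ra$. Then $\wt_\lambda(\Eis_P\cA)\le w$, and the
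natural morphism
\[
\CT_\lambda^w(\Eis_P\cA)\to\cA
\]
is an isomorphism. Consequently $\Eis_P$ is fully faithful on $\cW_M(\chi)$.
\end{thm}

\begin{proof}
We have $w=\la\nu_b+d\rho,\lambda\ra$, so the bound is \eqref{eq:polygon}.
Full faithfulness will follow from the isomorphism and Proposition \ref{prop:CT}.

Take a connected test scheme $S\to\cX_M$. Put $Z=S^\flat$, $m=w+c(Z)$ and
$Y=Z\times_{\cX_G}\cX_P$. The morphism $Z\to\cX_P$ defines a section $s:Z\to Y$.
We must show that
\[
\Gamma(Y,\qq^*\cA)\to\Gamma(Z,s^*\qq^*\cA)=\cA|_S\otimes\cO(S^\flat)
\]
is an isomorphism in weight $m$. This is Zariski local on $S$.
We use the notation of the proof of Theorem \ref{thm:bott}.
After shrinking $S$ and permuting coordinates of equal weight, we may assume that
$s$ lands in $Y_i$, and that $a_j>a_i$ for all $j<i$.

\emph{Step 1: cells of type $\mu\ne\lambda$ do not contribute.}
The difference $\lambda-\mu$ is a nonnegative combination of simple coroots.
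Suppose that $\la\nu_b,\lambda-\mu\ra=0$. Then only coroots of $\wh M$ occur, so
$\lambda-\mu$ is orthogonal to $\lambda$. This contradicts $|\mu|=|\lambda|$.
Hence $\la\nu_b,\mu\ra<\la\nu_b,\lambda\ra$, and by \eqref{eq:cell} such a cell
contributes only weights $<m$.

\emph{Step 2: the cells of type $\lambda$.}
A closed fixed point of $Y$ is a reduction to $\lsup P$ stable under the cocharacter
$\vartheta$ of Lemma \ref{lem:graded}. If its type is $\lambda$, then it contains the
$\lsup M$-torsor $\{t:\vartheta_t=\lambda\}$, and so it is the point given by $s$.
Thus the union $Z'$ of the cells of type $\lambda$ lies in $Z_i$, and its fixed
locus is $s(S)$ as a set.

At a point of $s(S)$, the complex $\LL_{Y/Z}=C(\fg/\fp)^\vee$ has negative weights.
So the cotangent space of $Y^\cl$ there has weights $\le0$.
The functions $f_j$ with $j<i$ have positive weight, so by Krull's intersection
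theorem they vanish on $Y^\cl$ near $s(S)$. The locus where they vanish locally is open
and invariant, and hence contains $Z'$.

It follows that $|Z'|$ underlies an open and closed subscheme $Y'$ of $Y_i$, and that
$Y'$ is negative. By Step 1, the restriction
$\Gamma(Y,\qq^*\cA)\to\Gamma(Y',\qq^*\cA)$ is an isomorphism in weight $m$.

\emph{Step 3: restriction to the section.}
The scheme $Y'$ is a probe of $\cX_M$ of type $\lambda$, and $c(Y')=c(Z)$.
So $\Gamma(Y',\qq^*\cA)$ has weights $\le m$. The section $s:Z\to Y'$ is a closed
immersion that is bijective on fixed points, and $\LL_s=s^*\LL_{Y/Z}[1]$ has negative
weights at those points. Lemma \ref{lem:app}(2) finishes the proof.
\end{proof}

\section{The decomposition}\label{sec:sod}

\subsection{Semiorthogonality}

\begin{lem}\label{lem:orth}
Let $b,b'\in\fB$, with $b'=(M',\chi')$. Suppose that $Z_G$ acts on
$\cF\in D^-(\cX_G)$ by $\chi'$, and that
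$\wt_\lambda(\cF)\le\la\nu_{b'}+d\rho,\lambda\ra$ for all $\lambda\in\Lambda^+$.
If $\Hom(\cF,\cD_b)\ne0$, then $b\le b'$.
\end{lem}

\begin{proof}
Write $b=(M,\chi)$. The functor $\Eis_P$ preserves characters of $Z_G$, so $\chi$ and
$\chi'$ agree on $Z_G$. By Proposition \ref{prop:CT}, we have
$\wt_\lambda(\cF)\ge\la\nu_b+d\rho,\lambda\ra$ whenever $M_\lambda=M$.
So $\nu_{b'}-\nu_b$ is nonnegative on the dominant cone of $X_*(A_M)_\Q$.

Let $\nu''$ be the average of $\nu_{b'}$ under the Weyl group $W_M$ of $\wh M$.
By duality of cones, $\nu''-\nu_b$ is a nonnegative combination of the
$W_M\rtimes\Delta$-averages of the simple roots in $\Phi_N$.
These averages are nonnegative combinations of positive roots.
So is $\nu_{b'}-\nu''$, because $\nu_{b'}$ is dominant.
\end{proof}

\subsection{Optimal cocharacters}
For $\cF\in\cD(\cX_G)$, put
\[
h_\lambda(\cF)=\wt_\lambda(\cF)-d\la\rho,\lambda\ra .
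\]
Let $r(\cF)$ be the least real number $r\ge0$ such that $h_\lambda(\cF)\le r|\lambda|$ for
all $\lambda\in\Lambda^+$. If $r(\cF)>0$, we call $\lambda\ne0$ \emph{optimal} when equality holds.

\begin{lem}\label{lem:kempf}
Suppose that $r=r(\cF)>0$.

(1) Optimal cocharacters exist, and being optimal depends only on the ray.
The number $r^2$ lies in a subgroup $\frac1k\Z$ that depends only on $G$ and the inner product.

(2) Let $\lambda$ be optimal. Put $M=M_\lambda$, $w=\wt_\lambda(\cF)$ and
$\nu=r\lambda/|\lambda|$. Then $\CT_\lambda^w(\cF)$ is a nonzero finite sum of objects of
windows $\cW_M(\chi)$, where $b=(M,\chi)$ lies in $\fB$ and $\nu_b=\nu$.

(3) There are only finitely many optimal rays.
\end{lem}

\begin{proof}
(1) Let $h_\lambda(\cF)>0$ and $M=M_\lambda$. Let $\sigma$ be the closed dominant cone in
$X_*(A_M)_{\mathbf R}$. By Lemma \ref{lem:standard}, there is a character $\chi$ of $A_M$
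such that $\xi=\chi^\natural-d(\rho-\rho_M)$ satisfies
\[
\la\xi,\lambda\ra=h_\lambda(\cF),\qquad
\la\xi,\lambda'\ra\le h_{\lambda'}(\cF)\quad\text{for all }\lambda'\in\sigma\cap\Lambda .
\]
In particular, optimality depends only on the ray.

Let $\xi'$ be the point of $\sigma$ nearest to $\xi$. Then
$\la\xi,\lambda\ra\le|\xi'||\lambda|$ and $\la\xi,\xi'\ra=|\xi'|^2$.
The point $\xi'$ is the orthogonal projection of $\xi$ to the span of a face of
$\sigma$. So it lies in a fixed lattice in $\Lambda_\Q$, independent of $\cF$ and $\lambda$.
Taking for $\lambda'$ a multiple of $\xi'$, we get
\[
h_\lambda(\cF)/|\lambda|\le|\xi'|\le h_{\lambda'}(\cF)/|\lambda'|\le r .
\]
Hence $r$ is the supremum of the norms of a bounded set of lattice points $\xi'$.
This supremum is attained, and the corresponding $\lambda'$ is optimal.

(2) Put $\cA=\CT_\lambda^w(\cF)$. It is nonzero by Proposition \ref{prop:CT}.
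By Lemma \ref{lem:CTweights}, every $M$-dominant $\mu$ satisfies
\[
\wt_\mu(\cA)\le d\la\rho,\mu\ra+\lim_{n\to\infty}r\bigl(|\mu+n\lambda|-n|\lambda|\bigr)
=\la\nu+d\rho,\mu\ra .
\]
If $\mu\in X_*(A_M)$, then any connected test scheme over $\cX_M$, with the trivial
action, gives a probe of type $\mu$ with $c=0$. So each character $\chi$ of $Z_M$
occurring in $\cA$ satisfies $\la\chi,\mu\ra\le\la\nu+d\rho,\mu\ra$.
Applying this to $\pm\mu$ gives $\chi^\natural=\nu+d(\rho-\rho_M)$.

There are finitely many such $\chi$. For each of them $(M,\chi)$ lies in $\fB$, because
$\nu$ is a positive multiple of $\lambda$. The displayed bound says that the
$\chi$-part of $\cA$ lies in $\cW_M(\chi)$.

(3) By (2), each optimal ray contains a point $\nu_b$ of norm $r$, and the $\nu_b$ lie
in a lattice.
\end{proof}

\begin{thm}\label{thm:sod}
(1) $\Hom(\cD_{b'},\cD_b)=0$ unless $b\le b'$.

(2) Choose a total order on $\fB$ refining $\le$. Every $\cF\in\cD(\cX_G)$ has a unique
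finite filtration $0=\cF_0\to\cF_1\to\dots\to\cF_n=\cF$ whose graded pieces are nonzero
objects of $\cD_{b_1},\dots,\cD_{b_n}$, with $b_1,\dots,b_n$ strictly increasing.

(3) Let $b=(M,\chi)\in\fB$, and suppose that $Z_G$ acts on $\cF$ by $\chi$. Then all the
$b_i$ are $\le b$ if and only if $\wt_\lambda(\cF)\le\la\nu_b+d\rho,\lambda\ra$ for all
$\lambda\in\Lambda^+$.
\end{thm}

\begin{proof}
(1) Combine \eqref{eq:polygon} with Lemma \ref{lem:orth}.

(2) By Theorem \ref{thm:ff}, each $\cD_b$ is a full stable subcategory. Given (1), it is
enough to show that $\cF$ is a finite successive extension of objects of the $\cD_b$.
The reordering and the uniqueness are then formal.

Suppose that $r(\cF)=0$. Testing on central cocharacters, as in the proof of
Lemma \ref{lem:kempf}(2), shows that each character $\chi$ of $Z_G$ occurring in $\cF$
has $\chi^\natural=0$. So $\cF$ is a finite sum of objects of the windows $\cW_G(\chi)$.

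Suppose that $r=r(\cF)>0$. We argue by induction on $r$, and then on the number of
optimal rays; this is legitimate by Lemma \ref{lem:kempf}.
Choose an optimal $\lambda$, and let $M$, $w$ and $\nu$ be as in that lemma.
Put $\cA=\CT_\lambda^w(\cF)$, and form the exact triangle
\[
\cF'\to\cF\to\Eis_P\cA .
\]
The last term is a finite sum of objects of the $\cD_b$. By \eqref{eq:polygon},
\[
h_{\lambda'}(\Eis_P\cA)\le\la\nu,\lambda'\ra\le r|\lambda'|,
\]
and the second inequality is strict off the ray of $\lambda$.
So $r(\cF')\le r$. If equality holds, every optimal ray of $\cF'$ is optimal for $\cF$.

The composite $\CT_\lambda^w(\cF)\to\CT_\lambda^w(\Eis_P\cA)\to\cA$ is the identity, and its
second arrow is an isomorphism by Theorem \ref{thm:ff}.
Hence $\CT_\lambda^w(\cF')=0$, that is, $h_\lambda(\cF')<r|\lambda|$.
So $\cF'$ has either a smaller $r$ or fewer optimal rays, and the induction applies.

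(3) One direction is \eqref{eq:polygon}. Conversely, suppose that $\cF\neq0$ satisfies the
bound. By (1), the morphism from $\cF$ to its last graded piece is nonzero.
So $b_n\le b$ by Lemma \ref{lem:orth}. Then $\cF_{n-1}$ also satisfies the bound, and
we conclude by induction on $n$.
\end{proof}

In particular, $\cW_G(\chi)$ consists exactly of the objects of $\cD(\cX_G)$ with central
character $\chi$ that are left orthogonal to all $\cD_b$ with $M\neq G$.

\subsection{The Kottwitz set}

\begin{prop}\label{prop:BG}
Let $\eta\in X^*(\wh T)$ be such that $\eta-d\rho$ is $W$-invariant. Then
$(M,\chi)\mapsto(M,\chi-\eta|_{Z_M})$ defines an isomorphism of ordered sets
$\fB\cong B(G)$. Such an $\eta$ exists if $d$ is even or if $G$ has connected center.
\end{prop}

\begin{proof}
We recall Kottwitz's description of $B(G)$ for quasi-split $G$ (\cite{Kot}).
The basic elements of $B(M)$ are classified by $X^*(Z_M)$, and the element $\kappa$ has
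Newton point $\kappa^\natural$. The set $B(G)$ is the disjoint union, over standard $M$,
of those basic elements of $B(M)$ whose Newton point is dominant with centralizer $M$.
Two elements are comparable when they agree on $Z_G$ and their Newton points are comparable.

Now $(\chi-\eta|_{Z_M})^\natural$ differs from $\nu_b$ by the $\Delta$-average of
$\eta-d\rho$. This average is central and independent of $b$, which proves the first claim.
If $d$ is even, take $\eta=d\rho$. If $G$ has connected center, then the derived group
of $\wh G$ is simply connected, and we take any $\eta$ that pairs to $d$ with each
simple coroot.
\end{proof}

The relation $\le$ is antisymmetric even when $\eta$ does not exist, because the kernel
of $X^*(Z_M)\to X^*(Z_G)$ is torsion-free.

\section{Examples of objects in the windows}\label{sec:examples}

\subsection{Regular Newton points}
Let $D^-(\mathrm{sm}\,T(F))$ be the bounded above derived category of smooth
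representations of $T(F)$ on $p$-power torsion $\cO$-modules.

\begin{cor}
Let $G$ be split, with split maximal torus $T$, and let $b=(T,\chi)\in\fB$. Then
$\cD_b\simeq D^-(\mathrm{sm}\,T(F))$.
\end{cor}

\begin{proof}
By (X4) and (X5), $\cX_T=\spf R\times B\wh T$, where $R$ is the completed group ring of
$T(F)$. An object with character $\chi$ has the form $K\boxtimes\chi$.
For a probe $Z=\spec B$, the morphism to $\spf R$ factors through $\spec B_0$.
So the pullback of $K$ has weights at most $\tp B=c(Z)$, and the window condition is
automatic. Thus $\cW_T(\chi)=D^-(\spf R)$.

The ring $R$ is Noetherian, and its torsion modules are the smooth representations of
$T(F)$. Local cohomology identifies $D^-(\spf R)$ with their bounded above derived
category. Now apply Theorem \ref{thm:ff}.
\end{proof}

\subsection{The group $\GL_n$}
Here an element of $\fB$ is a sequence of pairs $(n_i,\chi_i)$ with $\sum n_i=n$, such that
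the numbers
\[
\frac{\chi_i}{n_i}-d\sum_{j>i}n_j
\]
are strictly decreasing. These numbers are the slopes of the corresponding isocrystal,
for $\eta=d(n-1,\dots,1,0)$.

\begin{prop}
For $G=\GL_n$, every $\cD_b$ is nonzero.
\end{prop}

\begin{proof}
Choose absolutely irreducible mod $p$ representations of dimensions $n_i$.
They define a closed point of $\cX_M$ (\cite[Section 6.6]{EG23}) with automorphism group
$Z_M$. Let $\cA$ be the pushforward of $\chi$ from this point. It is coherent, so
Proposition \ref{prop:coh} for the group $M$ shows that no $\wt_\mu(\cA)$ is $+\infty$.

If $\mu$ is central, Lemma \ref{lem:standard}(2) for the group $M$ gives
$\wt_\mu(\cA)\le\la\chi,\mu\ra$. If $\mu$ is not central, the support of $\cA$ on a probe
of type $\mu$ is closed, invariant and disjoint from the fixed locus. So it is empty.
Hence $\cA\in\cW_M(\chi)$.
\end{proof}

The conjecture of \cite[Section 6.1]{EGH} attaches to locally algebraic types
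certain sheaves of rank one on potentially crystalline stacks, compatibly with Serre duality.
The next result shows that the self-dual line bundles on the smooth such stacks lie in
a basic window. Let $\cO(1)$ be the pullback, along the determinant, of the line bundle of
weight one on $\cC\times B\Gm$.

\begin{prop}
Let $i:\cY\to\cX_{\GL_n}$ be a potentially crystalline substack of regular Hodge type
(\cite[Theorem 4.8.12]{EG23}), and assume that $\cY$ is smooth over $\spf\cO$.
Let $\cL$ be a line bundle on $\cY$ with $\cL^{\otimes2}\cong\det\LL_\cY\otimes\cO(k)$.
Then $i_*\cL\in\cW_{\GL_n}(\chi)$, where $\chi=kn/2$.
\end{prop}

\begin{proof}
Let $Z$ be a probe of type $\lambda$, and let $Z'$ be a component of
$Z\times_{\cX_{\GL_n}}\cY$. Then $Z'$ is negative and good over $\spec\cO$.
Let $y$ be a closed fixed point of $Z'$, and let $m_j$ be the Euler characteristic of
the weight $j$ part of $\LL_{\cY,y}$.
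By (X1) and (X2), $e(\LL_{\cX_{\GL_n}})=-2d\la\rho,\lambda\ra$. So
\[
e(\LL_{Z'})=c(Z)+2d\la\rho,\lambda\ra-\sum_{j>0}jm_j .
\]
The weight of $\cL_y$ is $\la\chi^\natural,\lambda\ra+\frac12\sum_{j>0}j(m_j-m_{-j})$.
Lemma \ref{lem:app}(1) now gives
\[
\tp\Gamma(Z',\cL)-c(Z)=\la\chi^\natural+2d\rho,\lambda\ra-\tfrac12\sum_{j>0}j(m_j+m_{-j}).
\]

Since $\cY$ is smooth, the graded point $y$ lifts to a graded potentially crystalline
representation in characteristic zero. Write $\bigoplus_jV_j$ for its adjoint
representation. The tangent complex of $\cY$ there has cohomology $H^0$ and $H^1_f$ of
the adjoint representation (\cite{Kis}). By \cite[Corollary 3.8.4]{BK},
\[
m_{-j}=\dim D_{\mathrm{dR}}(V_j)/\mathrm{Fil}^0 .
\]
For $j\neq0$ the Hodge-Tate weights of $V_j$ are nonzero, by regularity, and
$V_{-j}=V_j^\vee$. So $m_j+m_{-j}=d\dim V_j$, and
$\sum_{j>0}j(m_j+m_{-j})=2d\la\rho,\lambda\ra$.
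Hence $\tp\Gamma(Z',\cL)-c(Z)=\la\chi^\natural+d\rho,\lambda\ra$.
\end{proof}

The proof shows that the window inequality for $i_*\cL$ is an equality whenever $\cY$
has a graded point of type $\lambda$.

\appendix

\section{Top weights under base change}

Let $Z=\spec B$ be negative, and let $K$ be a bounded above complex of $B_0$-modules.
Write $\supp K\subset Z^0$ for the set of points $z$, not necessarily closed, at which
$K\otimes_{B_0}\kappa(z)\ne0$. Equivalently, $K_z\otimes\mathrm{Kos}_z\ne0$, where
$\mathrm{Kos}_z$ is the Koszul complex on generators of the prime ideal of $z$.
Since $\pi_0B_0$ is Noetherian, $K=0$ if and only if $\supp K$ is empty.

\begin{lem}\label{lem:app}
Let $g:Z'\to Z$ be a good morphism of connected negative schemes, and put $e=e(\LL_g)$.
Let $K$ be a bounded above graded complex on $Z$, and let $m\in\Z$.

(1) If $\tp K\le m$, then $\tp g^*K\le m+e$, and $\supp(g^*K)_{m+e}$ is the preimage of
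$\supp K_m$ in $Z'^0$.

(2) Suppose that $\tp K\le m$, that $g$ is a closed immersion which is bijective on
fixed points, and that $\LL_g$ has only negative weights at the fixed points.
Then $K_m\to(g^*K)_m$ is an isomorphism.

(3) If $K$ is pseudo-coherent and $\tp g^*K\le m+e$, then the localization of $K$ at any
point of $g(Z'^0)$ has weights $\le m$.
\end{lem}

\begin{proof}
Write $Z=\spec B$ and $Z'=\spec B'$. First let $B'$ be a polynomial ring over $B$ on
variables of weights $\le0$. Then $g^*K$ is a sum of copies of $K$ with lowered weights.
It contains as a summand the flat base change of $K$ along the variables of weight zero.
So (1) and (3) are clear in this case. Since $Z'$ is negative, we may therefore assume
that $B\to B'$ is surjective on $\pi_0$.

Localize at a point $z\in Z'^0$, so that both rings are local in the graded sense.
Build $B'$ from $B$ by attaching homogeneous cells of dimensions $1,2,\dots$, using at
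each stage a minimal set of generators of the lowest homotopy group of the cofiber.
By minimality, the $n$-cells correspond to a homogeneous basis of
$H^{-n}(\LL_g\otimes\kappa(z))$. Since $g$ is good, all cells of positive weight have
dimension one, and their weights add up to $e$.
We follow $K$ through the cell attachments.

\emph{(a) A $1$-cell of weight $a>0$.}
It is attached along an element of $\pi_0B$ of weight $a$, which is zero.
So $K$ is replaced by the sum of $K$ and a shift of $K$ with weights raised by $a$.
The top weight goes up by $a$, and the top piece is only shifted in degree.
We replace $m$ by $m+a$.

\emph{(b) A $1$-cell of weight $a\le0$.}
Here $K$ is replaced by the cone $K/f$ of an element $f$ of weight $a$ in the homogeneous
maximal ideal. A bound $\tp K\le m$ is preserved. Under this bound, if $a<0$ then
$(K/f)_m=K_m$. If $a=0$ then $(K/f)_m=K_m/f$. In that case $f$ acts nilpotently on the
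cohomology of $K_m\otimes\mathrm{Kos}_z$, so this complex is nonzero if and only if its
cone under $f$ is, and they have the same top degree.

Suppose instead that $K$ is pseudo-coherent, and that its part $K_{>m}$ of weights $>m$
is nonzero, with top degree $i$. Then $H^i(K_{>m})$ is a finitely generated graded
quotient of $H^i(K)$. Its cokernel under $f$ is $H^i((K/f)_{>m})$, and this is nonzero
by Nakayama's lemma.

\emph{(c) The cells of a dimension $n\ge2$.}
They span a graded free abelian group $V$ of weights $\le0$. The new module has an
exhaustive increasing filtration with graded pieces $K\otimes\Sym^j(V[n])$ for $j\ge0$.
For $j\ge1$, the complex $\Sym^j(V[n])$ has weights $\le0$ and lies in degrees $\le-2$.

So a bound $\tp K\le m$ is preserved. Under this bound, the top cohomology of
$K_m\otimes\mathrm{Kos}_z$ is unchanged, and this complex stays zero if it was zero.
If $V$ has negative weights, then $K_m$ itself is unchanged.
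Without the bound, the top cohomology of $K_{>m}$ is unchanged.

All these assertions pass to the colimit over the cells. This proves (1) and (3).
In (2) all cells have negative weight, so $K_m$ never changes.
\end{proof}

\end{document}
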